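\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\calclayout

\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\eps{\varepsilon}
\def\Var{\operatorname{Var}}
\def\Cov{\operatorname{Cov}}
\def\Corr{\operatorname{Corr}}
\def\Stab{\operatorname{Stab}}
\def\mux{\operatorname{mux}}
\def\Re{\operatorname{Re}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\ip}[1]{\langle#1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Sharp Noise Sensitivity and Resilience of Hierarchical Functions]{Sharp Noise Sensitivity and Approximate Resilience of Hierarchical Functions}
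\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Li and Mossel proved that a depth-$d$ tree composition of functions that are $\eps$-far from linear has noise stability exponentially small in $d$. Under a weaker hypothesis, we find the exact worst case for the weight below every degree. This gives the optimal stability bound $O_\eps((1-\eps)^d\rho(1-\rho)^{-\alpha})$, where $\alpha=\log\frac1{1-\eps}/\log(1+\eps)$.

We then strengthen noise sensitivity to resilience: a balanced Boolean hierarchical function is close to a bounded function with no spectrum up to any given degree $o((1+\eps)^{d/2})$. This raises the Statistical Query lower bounds for agnostically learning hierarchical functions and percolation crossings from $n^{\Omega(\log n/\log\log n)}$ to $\exp(n^{\Omega(1)})$.

Finally, we show that resilience need not persist up to the degree $(1+\eps)^d$ predicted by the spectrum. For every $q<2$, the recursive multiplexer has $L^q$ approximations whose degree is polynomially smaller than is possible in $L^2$. The same construction disproves, for $1<q<2$, the heat smoothing conjecture of Mendel and Naor and the Bernstein--Markov conjecture of Eskenazis and Ivanisvili on the hypercube.
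\end{abstract}

\maketitle

\section{Introduction}

This paper asks how far a deep composition of non-linear functions must be from every low-degree polynomial. Compositions along a tree are a common model for the hierarchical structure that deep networks are thought to exploit~\cite{MLP}. The distance to low-degree polynomials controls two different things. In $L^2$ it measures noise sensitivity~\cite{BKS,OD}. In $L^1$ it governs the complexity of agnostic learning in the Statistical Query (SQ) model~\cite{KKMS,DFTWW,DKPZ}.

Particular recursive constructions, such as iterated majority, have long been known to be noise sensitive~\cite{BKS,MO}. Li and Mossel~\cite[Theorems 1.4 and 1.9]{LM} showed that this is a general phenomenon. If $f$ is a depth-$d$ composition, on disjoint independent inputs, of functions that are $\eps$-far from linear, then for $\rho$-correlated inputs $X,Y$ and every $\delta<\eps$,
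\begin{equation}\label{eq:LM}
 \abs{\Corr(f(X),f(Y))}\le(1-\delta)^{d-C_{\eps,\delta}\log\frac1{1-\rho}}.
\end{equation}
On the hypercube they passed from $L^2$ to $L^1$ by a hypercontractive argument of Dachman-Soled, Feldman, Tan, Wan and Wimmer~\cite{DFTWW}. For $d=\Theta(\log n)$ this reaches degree of order $d/\log d$, although the $L^2$ degree is exponential in $d$.

We obtain the exact answer in $L^2$ and an exponential lower bound in $L^1$. We also show that the two problems have different exponential rates.

\subsection{Our Results}
\subsubsection{Noise stability}
Let $X_1,\dots,X_n$ be independent, with values in arbitrary spaces. Fix a rooted tree with leaf set $[n]$, and let $X_v$ be the collection of inputs below a vertex $v$.

\begin{definition}\label{def:hier}
A \emph{hierarchy} consists of a closed space $V_v\subseteq L^2(X_v)$ of mean-zero functions for each vertex $v$, and a number $\eps_v\in[0,1]$ for each internal vertex $v$, such that every $f\in V_v$ at an internal vertex has the form
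\begin{equation}\label{eq:hier}
 f=\sum_{A}f^A,\qquad f^A\in\bigotimes_{u\in A}V_u,\qquad \sum_{\abs A\ge2}\norm{f^A}_2^2\ge\eps_v\norm f_2^2.
\end{equation}
Here $A$ ranges over the nonempty sets of children of $v$. A nonconstant $f$ is \emph{hierarchical} if $f-\E f$ lies in the space at the root. Its \emph{gain} $\Lambda$ is the minimum of $\prod_v(1+\eps_v)$ over paths from the root to a leaf. It is \emph{$(\eps,d)$-hierarchical} if all $\eps_v\ge\eps$ and all leaves have depth at least $d$; then $\Lambda\ge(1+\eps)^d$.
\end{definition}

Both classes studied in \cite{LM} are $(\eps,d)$-hierarchical. For multilinear compositions, take $V_v$ to be the span of the centered output at $v$. For non-separable compositions, take all centered $L^2$ functions of that output. Definition~\ref{def:hier} asks for non-linearity only of those features of an output that are used higher in the tree. Nested spaces of this kind are familiar from hierarchical tensor formats~\cite{HK}.

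Write $f=\sum_Sf_S$ for the Efron--Stein decomposition, and put
\[ \Stab_\rho(f)=\frac1{\Var(f)}\sum_{S\ne\emptyset}\rho^{\abs S}\norm{f_S}_2^2. \]
Let $(Z_d)$ be the Galton--Watson process with $Z_0=1$ and offspring generating function $G(x)=G_\eps(x)=(1-\eps)x+\eps x^2$. Thus $\E\rho^{Z_d}$ is the $d$-fold iterate $G^d(\rho)$. For $0<\eps<1$ set
\[ \alpha=\frac{\log\frac1{1-\eps}}{\log(1+\eps)},\qquad \Psi(x)=\frac{x}{(1-x)^\alpha},\qquad C_\eps=\exp\Big(\frac{\eps}{2(1-\eps)^2}\Big). \]

\begin{theorem}\label{thm:main}
Let $0<\eps<1$ and $0\le\rho<1$, and let $f(X)$ be $(\eps,d)$-hierarchical.
\begin{enumerate}
\item For every integer $D\ge1$,
\[ \frac1{\Var(f)}\sum_{1\le\abs S\le D}\norm{f_S}_2^2\le\P(Z_d\le D)=\Theta_\eps\big(\min\{1,(1-\eps)^dD^\alpha\}\big). \]
\item Suppose the pairs $(X_i,Y_i)$ are independent and $f'(Y)$ is $(\eps,d)$-hierarchical with leaf spaces $V_i'$. If $\abs{\Corr(u,u')}\le\rho$ for all $i$ and all nonzero $u\in V_i$, $u'\in V_i'$, then
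\[ \abs{\Corr(f(X),f'(Y))}\le G^d(\rho)\le C_\eps(1-\eps)^d\frac{\rho}{(1-\rho)^\alpha}. \]
More precisely,
\begin{equation}\label{eq:twosided}
 (1-\eps)^d\Psi(\rho)\le\Psi(G^d(\rho))\le C_\eps(1-\eps)^d\Psi(\rho).
\end{equation}
\end{enumerate}
Moreover, with no assumption on the individual $\eps_v$, every hierarchical function of gain $\Lambda$ satisfies
\begin{equation}\label{eq:gain}
 \Stab_\rho(f)\le\frac{\rho}{\rho+\Lambda(1-\rho)}.
\end{equation}
\end{theorem}

So in \eqref{eq:LM} one may take $\delta=\eps$, and the right power of $\frac1{1-\rho}$ is $\alpha$. The next example shows that the bounds $\P(Z_d\le D)$ and $G^d(\rho)$ are attained for all values of the parameters, by $\pm1$-valued functions.

\begin{example}\label{ex:address}
Let $\pi$ be a probability measure on $[k]$ with $\sum_a\pi_a^2=1-\eps$. The addressing gate $(y,x_1,\dots,x_k)\mapsto x_y$ maps independent inputs of law $\pi$ to an output of law $\pi$. For every mean-zero $\phi$,
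\[ \phi(x_y)=\sum_a\pi_a\phi(x_a)+\sum_a(1_{\{y=a\}}-\pi_a)\phi(x_a). \]
This has relative weight exactly $1-\eps$ in degree one and $\eps$ in degree two. Compose the gate along a complete tree of depth $d$. For any nonconstant function of the output, every step in the proof of Lemma~\ref{lem:dom} is an equality, so its degree is distributed exactly as $Z_d$.
\end{example}

\begin{remark}
For the two classes of \cite{LM}, the intermediate bound $G^d(\rho)$ already appears in the proof of \eqref{eq:LM}. The branching description of the spectrum of an iterated Boolean function is folklore, and $\alpha$ is the classical Schr\"oder exponent of $Z_d$; see~\cite{FW}. Part (1) is a stochastic domination, which does not follow from a comparison of generating functions.
\end{remark}

\subsubsection{Resilience}
A function $p\in L^2(X)$ has \emph{degree} at most $D$ if $p_S=0$ for $\abs S>D$. Following~\cite{DFTWW}, a $\pm1$-valued $f$ is \emph{$\gamma$-approximately $D$-resilient} if $\norm{f-g}_1\le\gamma$ for some $[-1,1]$-valued $g$ with $g_S=0$ for all $\abs S\le D$. Without the boundedness of $g$, this would be a consequence of small low-degree weight. The following lemma supplies boundedness on every product space.

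\begin{lemma}\label{lem:L1}
Let $f(X)$ be nonconstant and $\pm1$-valued, let $D\ge1$ and $0<t\le1$, and put
\[ \gamma=\abs{\E f}+D\sqrt{8t}+\sqrt{\Stab_{1-t}(f)}. \]
Then $\norm{f-p}_1\ge1-\gamma$ for all $p$ of degree at most $D$, and $f$ is $\gamma$-approximately $D$-resilient.
\end{lemma}

The closest earlier result is a Gaussian inequality of Diakonikolas, Kane, Pittas and Zarifis~\cite[Theorem 1.5]{DKPZ}. It has the same quadratic relation between $D$ and $1/t$, but does not give distance tending to $1$. Our use of Markov's polynomial inequality follows \cite[Lemma 5.4]{FHKL}.

\begin{theorem}\label{thm:res}
For every $D\ge1$, a $\pm1$-valued hierarchical function $f$ of gain $\Lambda$ is $\big(\abs{\E f}+4(D^2/\Lambda)^{1/4}\big)$-approximately $D$-resilient. In particular, a balanced $\pm1$-valued $(\eps,d)$-hierarchical function is $o(1)$-approximately $D$-resilient whenever $D=o((1+\eps)^{d/2})$.
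\end{theorem}

\subsubsection{The limits of resilience}
By Theorem~\ref{thm:main}, the weight below degree $D$ is negligible for all $D=o((1+\eps)^d)$. One would expect Theorem~\ref{thm:res} to hold in that whole range. This is false. Let
\[ \mux(x_0,x_1,x_2)=\frac{1+x_0}2\,x_1+\frac{1-x_0}2\,x_2, \]
and let $h_d$ be its $d$-fold composition on $3^d$ uniform $\pm1$ bits. This is Example~\ref{ex:address} with $k=2$ and $\eps=\frac12$. It is balanced, and approximating it in $L^2$ requires degree $\Omega((3/2)^d)$.

\begin{theorem}\label{thm:gap}
For every $1\le q<2$ there are $c,C>0$ and an integer $K$ such that the following hold for all $d$.
\begin{enumerate}
\item For every $0<\gamma\le\frac12$, there is a real polynomial $p$ of degree at most $C(\frac32-c)^d\log\frac1\gamma$ with $\norm{h_d-p}_q\le\gamma$.
\item The product of $K$ copies of $h_d$ on disjoint variables is within $\frac1{10}$ in $L^q$ of a real function whose Fourier coefficients vanish below degree $(\frac32+c)^d/C$.
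\end{enumerate}
\end{theorem}

\begin{remark}
For $\eps=\frac12$, the best exponential rate for the degree in Theorem~\ref{thm:res} is therefore at least $\sqrt{3/2}$ and strictly less than $3/2$. We do not determine it.
\end{remark}

\subsection{Applications}
An SQ algorithm learns about a labeled example $(x,y)$ by asking for expectations of $[-1,1]$-valued functions, which are answered up to an additive tolerance. Its excess error is the misclassification probability of its output minus that of the best function in the class.

\begin{theorem}\label{thm:sq}
Let $(\Omega,\mu)$ be a probability space, and let $f:\Omega^k\to\{\pm1\}$ be $\gamma$-approximately $D$-resilient under $\mu^k$. For $n>k^2$, let $\mc C$ be the class of functions $f(x_{i_1},\dots,x_{i_k})$ on $(\Omega^n,\mu^n)$ with distinct indices, and put $\tau=(k^2/n)^{D/4}$. Any SQ algorithm for agnostically learning $\mc C$ that makes at most $1/\tau$ queries of tolerance $\tau$ has, on some instance, excess error at least $(1-\gamma-\tau)/2$ with probability at least $1-2\tau$.

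In particular, fix $\eps>0$ and $a<\frac12$. If $f$ is $(\eps,d)$-hierarchical with $k\le n^a$ and $d=\Omega(\log n)$, then excess error below $\frac{1-\abs{\E f}}2-o(1)$ requires the number of queries or the inverse tolerance to be at least $\exp((1+\eps)^{d/2})=\exp(n^{\Omega(1)})$.
\end{theorem}

The first assertion is a version of \cite[Theorem 1.1]{DFTWW}. The second improves the bound $n^{\Omega(\log n/\log\log n)}$ of \cite[Theorem 1.10]{LM}. Its error threshold is optimal, since a constant hypothesis achieves $\frac{1-\abs{\E f}}2$. For Gaussian inputs it replaces the threshold $\frac{1-\E[f]^2}8$ of \cite[Theorem 1.13]{LM}. In the other direction, Theorem~\ref{thm:gap} and $L^1$ regression~\cite{KKMS} learn the class built from $h_d$ to any constant excess error in time $n^{O((3/2-c)^d)}$.

Since Lemma~\ref{lem:L1} needs no tree, it also improves the quasi-polynomial bound of \cite[Theorem 1.12]{LM}.

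\begin{corollary}\label{cor:perc}
Let $f$ be the $\pm1$ indicator of a left-to-right crossing of the $m\times m$ rhombus in critical site percolation on the triangular lattice. For every $\delta>0$, it is $o(1)$-approximately $m^{3/8-\delta}$-resilient. If $k$ is the number of sites and $n=k^3$, then agnostically learning the associated class $\mc C$ with excess error $\frac12-o(1)$ has SQ complexity at least $\exp(m^{3/8-\delta})$.
\end{corollary}

Our last application concerns the Laplacian $\Delta f=\sum_S\abs Sf_S$ on the uniform hypercube. Let $1<q<\infty$. Eskenazis and Ivanisvili~\cite[\S1.2]{EI} conjectured that $\norm{\Delta p}_q\le C_q\deg(p)\norm p_q$. The heat smoothing conjecture of Mendel and Naor~\cite{MN} asserts that $\norm{e^{-t\Delta}u}_q\le C_qe^{-c_qkt}\norm u_q$ when $u$ has no Fourier coefficients below degree $k$. Both were posed for functions with values in any $K$-convex space. They are known for Boolean functions~\cite{HMO,DDK}, and in general with a polynomial loss~\cite{MN,EI}. A Gaussian gradient analogue of the first was recently proved for $q\ge2$~\cite{CCLZ}.

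\begin{corollary}\label{cor:conj}
Both conjectures fail for real-valued functions, for every $1<q<2$. More precisely, there is $c>0$ such that, for arbitrarily large $k$:
\begin{enumerate}
\item some nonzero $p$ of degree at most $k$ satisfies $\norm{\Delta p}_q\ge k^{1+c}\norm p_q$;
\item some nonzero $u$ with no Fourier coefficients below degree $k$ satisfies $\norm{e^{-t\Delta}u}_q\ge\frac12\norm u_q$ at $t=k^{c-1}$.
\end{enumerate}
\end{corollary}

\subsection{Section Overview}
Section~\ref{sec:stab} proves Theorem~\ref{thm:main}. Section~\ref{sec:res} treats resilience and the learning lower bounds. In Section~\ref{sec:mux} we show that suitable complex noise makes $h_d$ small in $L^q$ while preserving its $L^2$ norm. We use this to shift degrees by a constant factor once every bounded number of levels, which yields Theorem~\ref{thm:gap}.

\section{Noise stability of hierarchical functions}\label{sec:stab}
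\subsection{Preliminary setup}
We use the standard properties of the Efron--Stein decomposition~\cite[Chapter 8]{OD}. For a function $\varphi$ on the nonnegative integers, let $\varphi(\Delta)f=\sum_S\varphi(\abs S)f_S$. For complex $z$, let $T_zf=\sum_Sz^{\abs S}f_S$. If $\rho\in[0,1]$ and $Y$ is obtained from $X$ by resampling each coordinate independently with probability $1-\rho$, then $T_\rho f(X)=\E[f(Y)\mid X]$. Hence $T_\rho$ is a contraction on every $L^q$.

Let $\Delta_u$ be the analogue of $\Delta$ that counts only the leaves below $u$. These operators commute. The term $f^A$ in \eqref{eq:hier} has components only on sets $S$ that meet the subtrees of exactly the children in $A$. So different terms of \eqref{eq:hier} have disjoint Efron--Stein supports.

\subsection{Main lemma}
\begin{lemma}\label{lem:dom}
Suppose all $\eps_u\ge\eps$, and every leaf below $v$ is at distance at least $d$ from $v$. For every bounded nonincreasing $\varphi$ and every $f\in V_v$,
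\[ \ip{f,\varphi(\Delta_v)f}\le\E[\varphi(Z_d)]\,\norm f_2^2. \]
\end{lemma}
\begin{proof}
We induct on $d$. The case $d=0$ holds because $f$ has mean zero. Note that the inequality, once known on $V_u$, also holds on $V_u\otimes\mc H$ for any Hilbert space $\mc H$, by expanding in an orthonormal basis of $\mc H$.

Let $d\ge1$, and let $Z,Z'$ be independent copies of $Z_{d-1}$. By disjointness of supports, $\ip{f,\varphi(\Delta_v)f}=\sum_A\ip{f^A,\varphi(\Delta_v)f^A}$. A term with $\abs A=1$ is at most $\E[\varphi(Z)]\norm{f^A}_2^2$ by induction.

If $\abs A\ge2$, pick distinct $u,u'\in A$, and let $\Pi_k$ be the projection onto the eigenspace $\Delta_{u'}=k$. It acts only on the variables below $u'$, so the induction hypothesis at $u$ applies to $\Pi_kf^A$. With $\widetilde\varphi(k)=\E\varphi(Z+k)$, we get
\begin{align*}
 \ip{f^A,\varphi(\Delta_v)f^A}
 &\le\sum_k\ip{\Pi_kf^A,\varphi(\Delta_u+k)\Pi_kf^A}
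 \le\sum_k\widetilde\varphi(k)\norm{\Pi_kf^A}_2^2\\
 &=\ip{f^A,\widetilde\varphi(\Delta_{u'})f^A}
 \le\E[\varphi(Z+Z')]\,\norm{f^A}_2^2.
\end{align*}
The last step is the induction hypothesis at $u'$. These terms carry at least an $\eps$ fraction of $\norm f_2^2$, and $\E\varphi(Z+Z')\le\E\varphi(Z)$. The lemma follows, since $\E\varphi(Z_d)=(1-\eps)\E\varphi(Z)+\eps\E\varphi(Z+Z')$.
\end{proof}

\subsection{The sharp bounds}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
We start with \eqref{eq:twosided}. Since $1-G(x)=(1-x)(1+\eps x)$,
\[ \Psi(G(x))=(1-\eps)e^{\ell(x)}\Psi(x),\qquad \ell(x)=\log\Big(1+\frac{\eps x}{1-\eps}\Big)-\alpha\log(1+\eps x). \]
The choice of $\alpha$ gives $\ell(0)=\ell(1)=0$. As $\alpha>1$, the function $(1+\eps x)^\alpha$ lies below its chord on $[0,1]$, so $\ell\ge0$. As $\ell''\ge-\eps^2/(1-\eps)^2$,
\[ \ell(x)\le\frac{\eps^2x(1-x)}{2(1-\eps)^2}=(x-G(x))\log C_\eps. \]
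Along the orbit of $\rho$ the right side telescopes to at most $\log C_\eps$, proving \eqref{eq:twosided}.

The inequality in (1) is Lemma~\ref{lem:dom} with $\varphi=1_{[0,D]}$. To estimate its right side, take $\rho=1-\frac1{2D}$, so that $\rho^D\ge\frac12$ and
\[ \P(Z_d\le D)\le2G^d(\rho)\le2C_\eps(1-\eps)^d(2D)^\alpha. \]
Conversely, let $k\in\{0,\dots,d\}$ be maximal with $2(1+\eps)^k\le D$, or $k=0$ if $D=1$. Then $\P(Z_k\le D)\ge\frac12$. Requiring $Z_{d-k}=1$ gives $\P(Z_d\le D)\ge\frac12(1-\eps)^{d-k}$. If $k<d$, then $(1-\eps)^{-k}=(1+\eps)^{\alpha k}\ge(D/4)^\alpha$. This proves (1).

For (2), induction on the tree gives $f_S\in\bigotimes_{i\in S}V_i$, and likewise for $f'$. Independence of the pairs gives $\E[f_S(X)f'_{S'}(Y)]=0$ for $S\ne S'$. For $S=S'$, this pairing is a tensor product of $\abs S$ bilinear forms of norm at most $\rho$. Hence
\[ \abs{\Cov(f(X),f'(Y))}\le\sum_{S\neq\emptyset}\rho^{\abs S}\norm{f_S}_2\norm{f'_S}_2. \]
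Apply Cauchy--Schwarz and then Lemma~\ref{lem:dom} with $\varphi(k)=\rho^k$.

For \eqref{eq:gain}, let $s_v$ be the norm of the compression of $T_\rho$ to $V_v$, and let $s$ be the largest $s_u$ among the children of $v$. The compression to $\bigotimes_{u\in A}V_u$ has norm at most $s^{\abs A}$, so $s_v\le G_{\eps_v}(s)$. Therefore
\[ \frac{s_v}{1-s_v}\le\frac s{1-s}\Big(1-\frac{\eps_v}{1+\eps_vs}\Big)\le\frac1{1+\eps_v}\cdot\frac s{1-s}. \]
Follow the maximizing children from the root down to a leaf, where $s_v\le\rho$. At the root this gives $\frac{s_v}{1-s_v}\le\frac\rho{\Lambda(1-\rho)}$, which implies \eqref{eq:gain}.
\end{proof}

\section{Resilience and agnostic learning}\label{sec:res}
\subsection{From noise sensitivity to resilience}
The idea is that a low-degree function of bounded $L^1$ norm becomes noise stable once it is clipped to $[-1,1]$.

\begin{proof}[Proof of Lemma~\ref{lem:L1}]
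We may assume $\norm p_1\le2$, as otherwise $\norm{f-p}_1>1$. For any $b$ with $\abs b\le1$, the polynomial $\rho\mapsto\ip{T_\rho p,b}$ has degree at most $D$ and is bounded by $2$ on $[0,1]$. By Markov's polynomial inequality its derivative is bounded by $4D^2$ there. Writing $T=T_{1-t}$, we obtain $\norm{p-Tp}_1\le4D^2t$.

Let $\psi$ be a convex function with $\psi'(x)=\max\{-1,\min\{1,x\}\}$. Since $\psi'$ is nondecreasing and $1$-Lipschitz,
\[ \psi(y)\ge\psi(x)+\psi'(x)(y-x)+\tfrac12(\psi'(y)-\psi'(x))^2. \]
Let $Y$ be $X$ with each coordinate resampled with probability $t$. Substitute $y=p(Y)$ and $x=Tp(X)=\E[p(Y)\mid X]$. The linear term has mean zero and $\psi$ is $1$-Lipschitz, so
\[ \E\big[\big(\psi'(p(Y))-\psi'(Tp(X))\big)^2\big]\le2\big(\E\psi(p)-\E\psi(Tp)\big)\le8D^2t. \]
Consequently
\[ \E[f\psi'(p)]\le\E[f(Y)\psi'(Tp(X))]+D\sqrt{8t}\le\norm{Tf}_1+D\sqrt{8t}\le\gamma, \]
where we used $\norm{Tf-\E f}_2^2\le\Stab_{1-t}(f)$. Pointwise $\abs{f-p}\ge1-f\psi'(p)$, and so $\norm{f-p}_1\ge1-\gamma$.

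By the Hahn--Banach theorem there is $g$ with $\abs g\le1$ that is orthogonal to all functions of degree at most $D$ and has $\E[fg]\ge1-\gamma$. Then $\norm{f-g}_1=1-\E[fg]\le\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:res}]
By \eqref{eq:gain}, $\Stab_{1-t}(f)\le1/(\Lambda t)$. Take $t=1/(D\sqrt{8\Lambda})$ in Lemma~\ref{lem:L1}. Each of the two error terms is at most $(8D^2/\Lambda)^{1/4}$.
\end{proof}

\subsection{Statistical queries}
\begin{proof}[Proof of Theorem~\ref{thm:sq}]
Let $g$ witness resilience, and write $g^I(x)=g(x_I)$ for a tuple $I$ of $k$ distinct indices. The instance $I$ has $\pm1$ labels with $\E[y\mid x]=g^I(x)$. On it, some function in $\mc C$ has error at most $\gamma/2$.

We have $\ip{g^I,g^J}=0$ unless $I$ and $J$ share more than $D$ indices. For fixed $I$ and uniform $J$, this happens with probability at most $\binom k{D+1}(k/n)^{D+1}\le\tau^4$. Bounding the norm of the Gram matrix by its largest absolute row sum gives $\E_I\ip{\phi,g^I}^2\le\tau^4$ whenever $\abs\phi\le1$. So $\abs{\ip{\phi,g^I}}>\tau$ for at most a $\tau^2$ fraction of the tuples.

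Fix the randomness of the algorithm, and answer each query $\phi_0(x)+y\phi_1(x)$ by $\E\phi_0$. Let $h$ be the resulting output. Outside a fraction $(1/\tau+1)\tau^2\le2\tau$ of the tuples, all answers are valid and $\ip{h,g^I}\le\tau$, so $h$ has error at least $(1-\tau)/2$. Averaging over the randomness proves the first assertion. For the second, use Theorem~\ref{thm:res} with $D=\lceil(1+\eps)^{d/2}/\sqrt{\log n}\rceil$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:perc}]
By self-duality $\E f=0$. Garban, Pete and Schramm~\cite{GPS} proved that $\sum_{1\le\abs S\le M}\widehat f(S)^2\le m^{-1/2+o(1)}M^{2/3}$; this is also the estimate used in~\cite{LM}. With $M=m^{3/4-\delta/2}$ and $t=m^{-3/4+\delta}$, it gives $\Stab_{1-t}(f)=o(1)$. For $D=\lceil m^{3/8-\delta}\rceil$ and $\delta<\frac38$, we also have $D\sqrt t=o(1)$. Apply Lemma~\ref{lem:L1} and Theorem~\ref{thm:sq}.
\end{proof}

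\section{The recursive multiplexer}\label{sec:mux}
\subsection{Preliminary setup}
In this section $\eps=\frac12$, $\lambda=\frac32$, and $W_j=Z_j/\lambda^j$. Functions on the uniform cube are identified with multilinear polynomials. We allow complex coefficients, since real parts can be taken at the end. Let $Q^{=s}$ be the homogeneous part of $Q$ of degree $s$, and let $\norm{\widehat Q}_1$ be the sum of the absolute values of the coefficients. Let $Q\circ h_j$ be obtained by substituting disjoint copies of $h_j$ for the variables. This substitution preserves all $L^q$ norms, and $T_z(Q\circ h_j)=Q\circ T_zh_j$.

We have $\mux=\frac12(x_1+x_2+x_0x_1-x_0x_2)$. Hence, for a monomial $\chi_S$,
\[ \chi_S\circ h_j=\sum_U\pm2^{-\Sigma(U)}\chi_U. \]
Here $U$ is the leaf set of a depth-$j$ forest with roots $S$, in which every internal vertex selects one of the four monomials, and $\Sigma(U)$ is the number of internal vertices. The set $U$ determines the forest, and in particular determines $S$. The squared coefficients $4^{-\Sigma(U)}$ form a probability measure, under which the generation sizes of the $\abs S$ trees are independent copies of $(Z_l)$. It follows that
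\begin{equation}\label{eq:l1}
 \sum_{\Sigma(U)\le M}2^{-\Sigma(U)}\le2^M.
\end{equation}

We need two tail bounds. Hoeffding's lemma gives $\E e^{uW_{l+1}}\le\E e^{(u+u^2\lambda^{-l-2}/8)W_l}$, and $\sum_{l\ge0}\lambda^{-l-2}/8=\frac16$. If we iterate from $u=t\in[-1,1]$, the parameter stays in $[-2\abs t,2\abs t]$ and increases by at most $4t^2/6$ in total. Thus
\begin{equation}\label{eq:mgf}
 \E e^{tW_j}\le e^{t+t^2}\qquad(\abs t\le1).
\end{equation}
Next, $(Z_0+\dots+Z_{j-1})/(2\lambda^j)$ is a convex combination of $0,W_0,\dots,W_{j-1}$, so its exponential has mean at most $e^2$. Therefore
\begin{equation}\label{eq:size}
 \P\big(\Sigma(U)>16\lambda^jD\big)\le e^{-6D}\qquad\text{whenever }\abs S\le D.
\end{equation}

\subsection{Complex noise}
For a law $\nu$ on $\mathbb C$, let $\Phi\nu$ be the law of $\mux$ evaluated at three independent samples from $\nu$. We call $\xi$ symmetric if $-\xi$ has the same law. The map $\Phi$ preserves symmetry. On symmetric laws, it transforms both $\E\abs\xi^2$ and $\E\xi^2$ by $G(x)=(x+x^2)/2$.

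\begin{lemma}\label{lem:collapse}
Let $\xi_0$ be symmetric with $\E\abs{\xi_0}^2=1$ and $\abs{\E\xi_0^2}<1$, and let the law of $\xi_n$ be the $n$th iterate of its law under $\Phi$. Then $\norm{\xi_n}_q\to0$ for every $1\le q<2$.
\end{lemma}
\begin{proof}
We have $\E\abs{\xi_n}^2=1$ and $\E\xi_n^2\to0$. It suffices to prove convergence to $0$ in probability. Suppose that this fails.

\emph{Step 1: uniform integrability.}
Let $1<q<2$ and $m_n=\E\abs{\xi_n}^q$. Symmetry and the inequality $\frac12(\abs{a+b}^q+\abs{a-b}^q)\le\abs a^q+\abs b^q$, used twice, give
\[ m_{n+1}\le2^{1-q}(1+m_n)m_n. \]
If some $m_n$ were less than $2^{q-1}-1$, then $m_n\to0$, which we have excluded. So for all $n$ and $q$,
\[ \E\frac{\abs{\xi_n}^2-\abs{\xi_n}^q}{2-q}\le\frac{2-2^{q-1}}{2-q}. \]
Monotone convergence as $q\uparrow2$ gives $\E[\abs{\xi_n}^2\log\abs{\xi_n}]\le2\log2$.

Let $\mc K$ be the set of weak limit points of the laws of the $\xi_n$. It is nonempty, compact and uniformly square integrable. Its members are symmetric, with $\E\abs\xi^2=1$ and $\E\xi^2=0$. By tightness and the weak continuity of $\Phi$, we have $\Phi\mc K=\mc K$.

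\emph{Step 2: the limit laws are Gaussian mixtures.}
We claim that every $\nu\in\mc K$ is the law of $\sqrt H\mc N$, where $\mc N$ is a standard complex Gaussian and $H\ge0$ is independent of it, with $\E H=1$.

Choose $\nu_l\in\mc K$ with $\nu_0=\nu$ and $\Phi\nu_{l+1}=\nu_l$. Expanding $k$ times along the inputs $x_1,x_2$ represents $\nu$ as the law of $\sum_{i=1}^{2^k}c_i\zeta_i$. Here the $\zeta_i$ are independent samples from $\nu_k$, independent of the vector $(c_i)$. Each $c_i$ is distributed as $c=\prod_{l=1}^k\frac{1+Y_l}2$, with independent $Y_l\sim\nu_l$. In particular $H_k=\sum_i\abs{c_i}^2$ has mean $1$.

We show that $\max_i\abs{c_i}\to0$ in probability, by the usual size-biasing for branching random walks. Let $\P^*$ have density $2^k\abs c^2$. For $0<a<a'$,
\begin{equation}\label{eq:max}
 \P(\max_i\abs{c_i}>a)\le\E^*\big[\abs c^{-2}1_{\{\abs c>a\}}\big]\le a^{-2}\,\P^*(a<\abs c\le a')+(a')^{-2}.
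\end{equation}
Under $\P^*$, the variables $\log\abs{1+Y_l}$ are independent. By uniform square integrability their laws depend continuously on $\nu_l$, so they belong to a fixed compact family.

This family contains no point mass. Otherwise some $Y$ with law in $\mc K$ would have $\abs{1+Y},\abs{1-Y}\in\{0,b\}$ almost surely, for a constant $b$. Then $Y$ is either $\pm1$ or purely imaginary with $\abs Y^2=b^2-1$. Since $\E Y^2=0$, both cases have positive probability. This forces $b=2$ and $\E\abs Y^2>1$, a contradiction.

By compactness there is $\delta>0$ such that every law in the family gives mass at most $1-\delta$ to each interval of length $\delta$. The Kolmogorov--Rogozin inequality~\cite{Rog} says that a sum of $k$ independent variables with this property lies in any interval of fixed length with probability $O(k^{-1/2})$. Letting $k\to\infty$ and then $a'\to\infty$ in \eqref{eq:max} shows that $\max_i\abs{c_i}\to0$ in probability.

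Uniformly over $\mc K$, we have $\E e^{i\Re(u\zeta)}=1-\abs u^2/4+o(\abs u^2)$ as $u\to0$. Conditioning on $(c_i)$, we see that the characteristic function of $\nu$ is $\lim_k\E e^{-\abs u^2H_k/4}$. Let $H$ be a subsequential weak limit of $H_k$. This proves the claim, where $\E H=1$ because $\nu$ has second moment $1$.

\emph{Step 3: the derivatives are large.}
Evaluate $h_k$ at independent samples from some $\nu\in\mc K$. We claim that there is a $k$, independent of $\nu$, with
\begin{equation}\label{eq:deriv}
 \sum_{i=1}^{3^k}\E\big(\abs{\partial_ih_k}^2-1\big)_+\ge3.
\end{equation}
By the chain rule, $\partial_ih_k$ is a product of $k$ independent factors, one for each gate above the leaf $i$. A factor is $(1\pm Y)/2$ if the path enters the gate through $x_1$ or $x_2$, and $(Y-Y')/2$ if it enters through $x_0$. Here $Y,Y'$ are independent with a law in $\mc K$. By Step 2 these factors can be written as $(1\pm\sqrt H\mc N)/2$ and $\sqrt{H+H'}\mc N/2$. Given the standard exponential variable $\mc E=\abs{\mc N}^2$, their squared moduli have means $(1+\mc E)/4$ and $\mc E/2$.

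Let $R_1,R_2,\dots$ be independent, each distributed as $(1+\mc E)/4$ with probability $\frac23$ and as $\mc E/2$ with probability $\frac13$. By Jensen's inequality, the sum in \eqref{eq:deriv} is at least
\[ 3^k\,\E(R_1\cdots R_k-1)_+\ge3^k\,\P(R_1\cdots R_k\ge2). \]
By Cram\'er's theorem, the $k$th root of the right side tends to $\inf_{r\ge0}\phi(r)$, where
\[ \phi(r)=2\,\E\Big(\frac{1+\mc E}4\Big)^r+\E\Big(\frac{\mc E}2\Big)^r. \]
This function is convex, with $\phi(2)=\frac98$ and $\phi(3)=\frac54$. Integration by parts gives $\E[(1+\mc E)^2\log(1+\mc E)]=4+2g_0$ and $\E[\mc E^2\log\mc E]=3-2\gamma_0$. Here $g_0=\E\frac1{1+\mc E}=0.596\ldots$ is the Gompertz constant and $\gamma_0=0.577\ldots$ is Euler's constant. Hence
\[ \phi'(2)=\tfrac14(5+g_0-2\gamma_0-7\log2)=-0.10\ldots\in(-\tfrac18,0). \]
Convexity now gives $\phi\ge\frac98$ on $[0,2]$, $\phi\ge\frac98+\phi'(2)>1$ on $[2,3]$, and $\phi\ge\frac54$ on $[3,\infty)$. So $\inf\phi>1$, and \eqref{eq:deriv} holds for large $k$.

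\emph{Step 4: the tails grow.}
Fix such a $k$. For $B>0$, put $\beta(\nu)=\E(\abs\zeta^2-B)_+$ with $\zeta\sim\nu$. Let $\zeta_i\sim\nu$ be the inputs of $h_k$, and let $E_i$ be the event that $\abs{\zeta_l}^2\le B$ for all $l\ne i$. The events $E_i\cap\{\abs{\zeta_i}^2>B\}$ are disjoint. Write $h_k=a_i+\zeta_i\partial_ih_k$, where $a_i$ and $\partial_ih_k$ do not depend on $\zeta_i$. By convexity, the average of $(\abs{h_k}^2-B)_+$ over the sign of $\zeta_i$ is at least
\[ \big(\abs{\zeta_i}^2\abs{\partial_ih_k}^2-B\big)_+\ge\big(\abs{\partial_ih_k}^2-1\big)_+\big(\abs{\zeta_i}^2-B\big)_+. \]
It follows that
\[ \beta(\Phi^k\nu)\ge\beta(\nu)\sum_i\E\big[\big(\abs{\partial_ih_k}^2-1\big)_+1_{E_i}\big]. \]
By multilinearity, the variables $\abs{\partial_ih_k}^2$ are uniformly integrable over $\nu\in\mc K$. Also $\P(E_i^c)\le3^k/B$. So for large $B$, \eqref{eq:deriv} gives $\beta(\Phi^k\nu)\ge2\beta(\nu)$ for all $\nu\in\mc K$. Since $\beta\le1$ on $\mc K$, iteration forces $\beta=0$ on $\mc K$. But the laws in Step 2 have unbounded support. This contradiction completes the proof.
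\end{proof}

\begin{lemma}\label{lem:arc}
For every $1\le q<2$ and $\delta>0$, there are $\theta_0>0$ and $0<\sigma\le\frac18$ such that, for all large $j$,
\[ \norm{T_{\exp(w/\lambda^j)}h_j}_q\le\delta\qquad\text{whenever }\abs{w-i\theta_0}\le2\sigma. \]
\end{lemma}
\begin{proof}
By Kolmogorov's extension theorem, we can place bits on the infinite ternary tree so that each level is uniform and each bit is the multiplexer of its children. Let $\zeta_j(\theta)$ be $T_{\exp(i\theta/\lambda^j)}h_j$ evaluated at level $j$. For $j<j'$, expanding both functions at level $j'$ gives
\[ \norm{\zeta_j(\theta)-\zeta_{j'}(\theta)}_2^2=\E\abs{e^{i\theta W_j}-e^{i\theta W_{j'}}}^2. \]
By \eqref{eq:mgf}, the martingale $W_j$ converges in $L^2$ to a limit $W$, which is not constant because $W_1$ is not. So $\zeta_j(\theta)$ converges in $L^2$ to a symmetric variable $\zeta(\theta)$ with $\E\abs{\zeta(\theta)}^2=1$ and $\E\zeta(\theta)^2=\E e^{2i\theta W}$. Splitting at the root shows that $\Phi$ maps the law of $\zeta(\theta)$ to that of $\zeta(\lambda\theta)$.

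Choose $\theta>0$ with $\abs{\E e^{2i\theta W}}<1$. By Lemma~\ref{lem:collapse}, some $\theta_0=\lambda^n\theta$ has $\norm{\zeta(\theta_0)}_q<\delta/2$. The same then holds for $\zeta_j(\theta_0)$ when $j$ is large. Finally, if $\abs{w-i\theta_0}\le2\sigma\le\frac14$, then
\[ \norm{T_{\exp(w/\lambda^j)}h_j-\zeta_j(\theta_0)}_2^2=\E\abs{e^{(w-i\theta_0)W_j}-1}^2\le4\sigma^2\,\E[W_j^2e^{W_j/2}]. \]
By \eqref{eq:mgf} this is $O(\sigma^2)$ uniformly in $j$, so it suffices to take $\sigma$ small.
\end{proof}

\subsection{Shifting the degree}
Fix $q\in[1,2)$. Take $\theta_0$ and $\sigma$ from Lemma~\ref{lem:arc} with $\delta=e^{-42}$, and set
\[ \kappa=\frac{\sigma}{12\pi(\theta_0+1)^2}<\frac1{300},\qquad\eta=\kappa^2. \]
Then fix $j$ so large that Lemma~\ref{lem:arc} applies and $L=\lambda^j\ge8/\eta$. Composition with $h_j$ typically multiplies degrees by $L$. The next lemma changes this factor to $(1\pm\kappa)L$ at an exponentially small cost in $L^q$.

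\begin{lemma}\label{lem:shift}
Let $s$ be sufficiently large in terms of $q$ and $j$, and let $Q$ be homogeneous of degree $s$ with
\begin{equation}\label{eq:hyp}
 \norm{\widehat Q}_1\le e^{40s},\qquad\norm Q_2\le e^{\eta s}.
\end{equation}
There is a polynomial $P$ of degree at most $(1-\kappa)Ls$ such that
\[ \norm{Q\circ h_j-P}_q\le e^{-\eta s},\qquad\norm{\widehat P}_1\le e^{12Ls},\qquad\norm P_2\le e^{2s}. \]
There is also a polynomial that satisfies these three bounds and has no coefficients below degree $(1+\kappa)Ls$.
\end{lemma}
\begin{proof}
Take $b=1$ for the first assertion and $b=-1$ for the second. Put $F=Q\circ h_j$, $r=e^{\kappa/L}$ and $C_0=r/(r-1)$. On the circle $\abs z=r$, orthogonality and \eqref{eq:mgf} give
\begin{equation}\label{eq:circle}
 \norm{T_{z^b}F}_q\le\norm{T_{z^b}F}_2=\norm Q_2\big(\E e^{2b\kappa W_j}\big)^{s/2}\le e^{(b\kappa+3\eta)s}.
\end{equation}
Let $J$ be the arc $\{re^{i\theta/L}:\abs{\theta-\theta_0}\le\sigma\}$. For $z\in J$, Lemma~\ref{lem:arc} gives $\norm{T_{z^b}h_j}_q\le e^{-42}$, after complex conjugation if $b=-1$. By the triangle inequality and independence,
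\begin{equation}\label{eq:onarc}
 \norm{T_{z^b}F}_q\le\norm{\widehat Q}_1\norm{T_{z^b}h_j}_q^s\le e^{-2s}\qquad(z\in J).
\end{equation}

Let $\omega$ be the harmonic measure of $J$ in the disc $\abs z<r$, seen from $1$. On $J$ we have $\abs{z-1}\le2(\theta_0+1)/L$. The Poisson kernel $(r^2-1)/\abs{z-1}^2$ therefore gives
\[ \omega\ge\frac1{2\pi}\cdot\frac{2\sigma}L\cdot\frac{2\kappa/L}{4(\theta_0+1)^2/L^2}=6\eta. \]
The Poisson integral of $s(1_J-\omega)$ vanishes at $1$. Adding a harmonic conjugate and exponentiating, we get a bounded analytic function $A(z)=\sum_{l\ge0}a_lz^l$ on the disc with $A(1)=1$. Its boundary modulus is almost everywhere $e^{(1-\omega)s}$ on $J$ and $e^{-\omega s}$ off $J$. By \eqref{eq:circle} and \eqref{eq:onarc},
\[ \norm{A(z)T_{z^b}F}_q\le e^{(b\kappa-3\eta)s}\qquad\text{for almost every }\abs z=r. \]

Expand $A(z)T_{z^b}F=\sum_nc_nz^n$, where $c_n=\sum_ka_{n-bk}F^{=k}$ and $a_l=0$ for $l<0$. Then $\sum_nc_n=F$, and Cauchy's formula gives $\norm{c_n}_q\le r^{-n}e^{(b\kappa-3\eta)s}$. Let $M=(b-\kappa)Ls$ and $P_0=\sum_{n\le M}c_n$. We get
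\[ \norm{F-P_0}_q\le C_0r^{-M}e^{(b\kappa-3\eta)s}=C_0e^{-2\eta s}. \]
Moreover $P_0=\sum_km(k)F^{=k}$ with $m(k)=\sum_{l\le M-bk}a_l$. This multiplier vanishes unless $bk\le M$, which is the required restriction on degrees. Since $\abs{a_l}\le e^sr^{-l}$, we also have $\abs{m(k)}\le C_0e^s$.

Obtain $P$ from $P_0$ by deleting the monomials $\chi_U$ with $\Sigma(U)>16Ls$. By \eqref{eq:size}, the deleted part has $L^2$ norm at most $C_0e^{(1+\eta-3)s}$. By \eqref{eq:l1}, $\norm{\widehat P}_1\le C_0e^{41s}2^{16Ls}$. Finally $\norm P_2\le C_0e^{(1+\eta)s}$. The three bounds follow for large $s$, since $16\log2<11.1$ and $L>100$.
\end{proof}

The $L^2$ norm of $P$ may be large. However, its logarithm is only $O(1/L)$ times the new degree, and this is what allows the lemma to be applied again.

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
(1) Call $Q$ \emph{$D$-low} if $\deg Q\le D$, $\norm{\widehat Q}_1\le e^{20D}$ and $\norm Q_2\le e^{\eta D/2}$. Let $D$ be large and $D'=(1-\kappa)LD\ge\frac34LD$. We claim that if $Q$ is $D$-low, then $Q\circ h_j$ is within $e^{-\eta D/3}$ in $L^q$ of a $D'$-low polynomial $Q'$.

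Each $Q^{=s}$ with $s\ge D/2$ satisfies \eqref{eq:hyp}, and we apply the first assertion of Lemma~\ref{lem:shift} to it. Let $Q_*$ be the sum of the remaining parts. From $Q_*\circ h_j$, delete the monomials with $\abs U>D'$ or $\Sigma(U)>16LD$. For a forest with fewer than $D/2$ roots, \eqref{eq:mgf} with $t=\frac14$ gives
\[ \P(\abs U>D')\le\exp\big(-\tfrac3{16}D+\tfrac5{16}\cdot\tfrac D2\big)=e^{-D/32}. \]
Together with \eqref{eq:size}, this shows that the deleted part has $L^2$ norm at most $2e^{\eta D/2-D/64}\le e^{-\eta D}$. By \eqref{eq:l1}, the coefficients of the part that is kept have absolute sum at most $e^{12LD}$. Its $L^2$ norm is at most $e^{\eta D/2}$.

Let $Q'$ be the sum of all these pieces, of which there are at most $D$. Then $\deg Q'\le D'$, and
\[ \norm{\widehat{Q'}}_1\le De^{12LD}\le e^{20D'},\qquad\norm{Q'}_2\le De^{2D}\le e^{3D}\le e^{\eta D'/2}. \]
The error is at most $De^{-\eta D/2}\le e^{-\eta D/3}$, proving the claim.

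The polynomial $x_1$ is $D_0$-low for every $D_0\ge1$. Take $D_0$ large, and apply the claim with $D_n=((1-\kappa)L)^nD_0$ for $n=0,1,\dots$. Since composition with $h_j$ is an isometry, $h_{nj}$ is within $\sum_le^{-\eta D_l/3}\le2e^{-\eta D_0/3}$ of a polynomial of degree at most $D_n$. Taking $D_0=O(\log\frac1\gamma)$ proves (1) for $d=nj$, with $\frac32-c=\frac32(1-\kappa)^{1/j}$. For other $d$, compose with the remaining levels, of which there are fewer than $j$. This multiplies the degree by at most $2^j$.

(2) Call $Q$ \emph{$D$-high} if $Q^{=s}=0$ for $s<D$ and every $Q^{=s}$ satisfies \eqref{eq:hyp}. For such a $Q$ and large $D$, apply the second assertion of Lemma~\ref{lem:shift} to each homogeneous part, and let $Q'$ be the sum. The error is at most $\sum_{s\ge D}e^{-\eta s}\le e^{-\eta D/3}$.

Only parts with $s\le s'/L$ contribute to degree $s'$ of $Q'$. So in that degree the coefficients have absolute sum at most $s'e^{12s'}\le e^{40s'}$, and the $L^2$ norm is at most $(s'/L)e^{2s'/L}\le e^{3s'/L}\le e^{\eta s'}$. Thus $Q'$ is $(1+\kappa)LD$-high. Start from the $K$-high polynomial $x_1\cdots x_K$ with $K$ large, and iterate as in (1). Composition with the remaining levels cannot lower the minimum degree. Decreasing $c$ if necessary completes the proof.
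\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:conj}]
Let $p$ be given by Theorem~\ref{thm:gap}(1) with $\gamma=\frac1{10}$, and let $t=50\lambda^{-d}$. By \eqref{eq:gain}, $\norm{e^{-t\Delta}h_d}_2^2\le1/(2t\lambda^d)=\frac1{100}$. Hence $\norm{e^{-t\Delta}p}_q\le0.2$, while $0.9\le\norm p_q\le1.1$. As the semigroup is contractive,
\[ t\norm{\Delta p}_q\ge\norm{p-e^{-t\Delta}p}_q\ge0.7. \]
So $\norm{\Delta p}_q\ge\lambda^d\norm p_q/100$, whereas $\deg p=O((\lambda-c)^d)$. This proves (1).

Let $F$ be the product in Theorem~\ref{thm:gap}(2), let $u$ be its approximant, and let $t=\lambda^{-d}/(100K)$. Then
\[ \norm{F-e^{-t\Delta}F}_2^2\le t\ip{F,\Delta F}=tK\lambda^d=\tfrac1{100}. \]
So $\norm{e^{-t\Delta}u}_q\ge0.8\ge\frac12\norm u_q$, and by contractivity the same holds at all earlier times. Since $u$ has no coefficients below degree $(\lambda+c)^d/C$, this proves (2).
\end{proof}

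\end{document}
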